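\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\V{\mathcal V}
\def\vol{\mathrm{vol}}
\def\tr{\mathrm{tr}}
\def\dH{\,d\mathcal{H}^n}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Multiplicity one for compact Lagrangian singularities]{Multiplicity one for Lagrangian mean curvature flow: compact singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove multiplicity one theorems for compact singularities of embedded Lagrangian mean curvature flow. For oriented surfaces in $\C^2$ no further hypothesis is needed. In $\C^n$ we assume that the tangent flow is supported on a closed submanifold and that the initial condition is monotone, which is necessary for the conclusion. In both cases the tangent flow is unique and the singularity is of Type I. The method also applies to limits at infinite time, and it shows that Lagrangian self-shrinkers, as well as minimal Lagrangians in K\"ahler--Einstein manifolds of nonzero scalar curvature, have no embedded Lagrangian doublings.
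\end{abstract}

\maketitle

\section{Introduction}

We consider the multiplicity one problem for Lagrangian mean curvature flow: can several sheets of an embedded solution come together in a tangent flow? For surfaces in $\R^3$, Ilmanen \cite{ilmanen} conjectured that they cannot, and Bamler and Kleiner \cite{BK} proved it. In higher codimension there is no avoidance principle, and an embedded curve can shrink to a multiply covered circle. Multiplicity one is therefore a hypothesis in Schulze's uniqueness theorem for compact tangent flows \cite{schulze}, and in the work of Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} and of Li and Sz\'ekelyhidi \cite{LS} on conical Lagrangian singularities. As far as we know, in the Lagrangian setting it has been verified only under symmetry (see \cite{MW}) or under bounds on the density or on the tangent planes.

In this paper we treat compact tangent flows. We show that a tangent flow of an embedded monotone solution in $\C^n$ has multiplicity one whenever its support is a closed submanifold (Theorem A). For oriented surfaces we solve the compact case completely, with no assumption of monotonicity and none on the regularity of the support (Theorem B). We say nothing about noncompact tangent flows. Outside the case of oriented surfaces, we leave open the case of singular support, and also whether a solution that is not monotone can collapse onto a multiple of a closed self-shrinker.

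The same argument gives multiplicity one at infinite time in K\"ahler--Einstein manifolds (Theorem C). Its static version says that, for embedded Lagrangian self-shrinkers and for embedded minimal Lagrangians in nonzero scalar curvature, Hausdorff convergence to a smooth limit implies smooth convergence (Theorem D). No bound on volume or topology is required. The closest earlier result is due to Abouzaid and Imagi \cite{AI}. They use Floer theory to study special Lagrangians near a given one in a Calabi--Yau manifold, under hypotheses on its fundamental group.

The symplectic input is the theorem of Abouzaid and Kragh on exact Lagrangians in cotangent bundles. The main analytic step is an oscillation estimate for the primitive of the Liouville form (Proposition \ref{osc}). It builds on two ideas of Neves \cite{neves1, neves2}. The first is to combine this primitive with the Lagrangian angle into a solution of the heat equation and to compare two times. The second is to use discreteness of the periods in order to show that they vanish. Neves' results on connected components rest on lower volume bounds for intrinsic balls, which hold for surfaces and for almost calibrated Lagrangians. We avoid such bounds by localizing Huisken's formula in the values of the primitive. For Theorem B we also use the argument by which Smoczyk, and Chen and Ma in the branched case \cite{CM}, exclude Lagrangian self-shrinking spheres.

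Section \ref{prelim} fixes notation and contains the evolution equations and the results we quote. The theorems are stated in Section \ref{statement} and proved in Sections \ref{A}, \ref{B} and \ref{CD}. The examples in Section \ref{examples} show what goes wrong when hypotheses are dropped.

\section{Preliminaries}\label{prelim}

Let $(X,g,J)$ be a K\"ahler manifold of complex dimension $n$, with connection $D$ and symplectic form $\omega=g(J\cdot,\cdot)$. We work in two settings at once:
\begin{itemize}
\item[(I)] $X$ is compact, $\mathrm{Ric}=\kappa g$, and $f=0$;
\item[(II)] $X=\C^n$, $f=|x|^2/2$, and $\kappa=2$.
\end{itemize}
On a closed immersed Lagrangian $M$ with mean curvature vector $H$ we set
$$d\mu=e^{-f}\dH,\qquad \V(M)=\int_M d\mu,\qquad H_f=H+(Df)^{\bot},\qquad \alpha=\omega(\cdot,H_f)|_M.$$
We also write $\mathrm{div}_f=\mathrm{div}-\langle Df,\cdot\rangle$ and $\Delta_f=\mathrm{div}_f\nabla$. Note that $H_f=J\alpha^{\sharp}$. The flow
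\begin{equation}\label{flow}
\partial_s x=H_f
\end{equation}
preserves the Lagrangian condition and satisfies $\partial_s d\mu=-|H_f|^2d\mu$. Its stationary points are the minimal Lagrangians in setting (I) and the Lagrangian self-shrinkers in setting (II).

Let $\Omega$ be a local unit section of the canonical bundle and write $D\Omega=i\xi\otimes\Omega$. The {\em Lagrangian angle} $\theta$ is defined by $\Omega|_M=e^{i\theta}\vol_M$. It is standard that $d\xi$ is the Ricci form, that $\omega(\cdot,H)=d\theta-\xi$ on $M$, and that a Lagrangian variation with normal velocity $JW$ changes $\theta$ at the rate $\mathrm{div}\,W+\xi(JW)$. Put $\tilde\xi=\xi+\omega(Df,\cdot)$. In both settings $d\tilde\xi=\kappa\omega$, and along \eqref{flow}
$$\alpha=d\theta-\tilde\xi,\qquad \partial_s\theta=\mathrm{div}_f\,\alpha^{\sharp}+\tilde\xi(H_f).$$
By Cartan's formula, $\partial_s(\tilde\xi|_M)=d(\tilde\xi(H_f))-\kappa\alpha$. Hence
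\begin{equation}\label{alpha}
\partial_s\alpha=d\,\mathrm{div}_f\,\alpha^{\sharp}+\kappa\alpha,\qquad\mbox{so that}\qquad [\alpha_s]=e^{\kappa(s-s_0)}[\alpha_{s_0}].
\end{equation}

In $\C^n$ we have $\alpha=\omega(\cdot,H)-\lambda$, where $\lambda=\omega(x,\cdot)$, and the periods of $\omega(\cdot,H)$ lie in $\pi\Z$. A Lagrangian in $\C^n$ is {\em monotone}, with constant $c>0$, if $[\lambda]=c[\omega(\cdot,H)]$.

\subsection*{Near a stationary Lagrangian}
Fix a closed connected embedded Lagrangian $\Sigma$ with $H_f=0$. Let $U$ be a thin Weinstein neighborhood, identified with a disc bundle in $T^*\Sigma$. Denote by $P:U\to\Sigma$ the projection and by $r$ the distance to $\Sigma$. Let $\eta$ be the Liouville form of $T^*\Sigma$, with the sign for which $d\eta=\omega$. It vanishes at every point of $\Sigma$, so $|\eta|\leq Cr$. A Lagrangian in $U$ is {\em exact} if $\eta$ is exact on it.

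Let $o$ be the pullback under $P$ of the orientation bundle of $\Sigma$. Choose on $U$ a unit $(n,0)$-form $\Omega$, with values in $o$, which restricts to the volume form of $\Sigma$. The form $\tilde\xi-\kappa\eta$ is closed and pulls back to zero on $\Sigma$, so it equals $dh$ for a function $h$ vanishing on $\Sigma$. Replacing $\Omega$ by $e^{-ih}\Omega$, we obtain $\tilde\xi=\kappa\eta$. Every Lagrangian $M$ in $U$ then has an angle $\theta:M\to\R/\pi\Z$, and
\begin{equation}\label{key}
\alpha=d\theta-\kappa\eta.
\end{equation}

Extend the orthogonal projection onto the normal bundle of $\Sigma$ to a smooth field $\Pi$ of orthogonal projections on $U$. Define on $M$
$$\tau=(\tr_{TM}\Pi)^{1/2},\qquad E=\eta(Df)-\tr_{TM}D\eta.$$
A Lipschitz function on the bundle of $n$-planes which vanishes on the tangent planes of $\Sigma$ is bounded on $TM$ by $C(\tau+r)$. In particular,
\begin{equation}\label{tilt}
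|E|+|\sin\theta|+\bigl|(P^*d\mu_\Sigma-e^{-f}\mathrm{Re}\,\Omega)|_M\bigr|\leq C(\tau+r).
\end{equation}

\begin{lemm}\label{evol}
Let $(M_s)$ be a connected Lagrangian solution of \eqref{flow} in $U$. Then
\begin{equation}\label{dist}
(\partial_s-\Delta_f)\frac{r^2}{2}\leq-\tau^2+Cr.
\end{equation}
On the universal cover, $\eta$ and $\alpha$ have primitives $\beta$ and $\gamma$ with the following property. If $a(s)$ solves $a'+\kappa a=1$, then $w=\beta+a\gamma$ satisfies
\begin{equation}\label{heat}
(\partial_s-\Delta_f)w=E,
\end{equation}
and the periods of $dw=\eta+a\alpha$ do not depend on $s$.
\end{lemm}

\begin{proof}
A function $u$ on $X$ satisfies $(\partial_s-\Delta_f)u=-\tr_{TM}D^2u+\langle Df,Du\rangle$. Since $D^2(r^2/2)=\Pi+O(r)$, this gives \eqref{dist}.

We have $\partial_s(\eta|_M)=d(\eta(H_f))-\alpha$. By this and \eqref{alpha}, we can add functions of $s$, first to $\gamma$ and then to $\beta$, so that
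$$\partial_s\gamma=\Delta_f\gamma+\kappa\gamma,\qquad \partial_s\beta=\eta(H_f)-\gamma.$$
On the other hand,
\begin{equation}\label{lap}
\Delta_f\beta=\tr_{TM}D\eta+\eta(H)-\eta((Df)^{\top})=\eta(H_f)-E.
\end{equation}
These three identities give \eqref{heat}. In particular $\partial_sw$ is single-valued, so the periods of $dw$ are constant.
\end{proof}

Embeddedness enters through the following result.

\begin{thm}[Abouzaid \cite{abouzaid}, Kragh \cite{kragh}]\label{AK}
Let $\Sigma$ be a closed connected manifold and $M$ a closed connected embedded exact Lagrangian in $T^*\Sigma$. Then the projection $M\to\Sigma$ is a homotopy equivalence.
\end{thm}

\begin{lemm}\label{degree}
Let $M\subset U$ be a closed connected embedded exact Lagrangian. For every real-valued lift $\theta$ of its angle,
$$\left|\int_M\cos\theta\,d\mu\right|\leq\V(\Sigma)+C\int_M(\tau+r)\,d\mu.$$
\end{lemm}

\begin{proof}
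The form $e^{-i\theta}\Omega|_M$ is real and nowhere zero, so it identifies $o|_M$ with the orientation bundle of $M$. Under this identification $\mathrm{Re}\,\Omega|_M=\cos\theta\,\vol_M$. By Theorem \ref{AK}, $P$ induces an isomorphism between the infinite cyclic groups $H_n(M;o)$ and $H_n(\Sigma;o)$. Thus $\int_MP^*d\mu_\Sigma=\pm\V(\Sigma)$, and we conclude by \eqref{tilt}.
\end{proof}

\subsection*{Limits of the flow}
Let $(M_s)_{s\geq s_0}$ be a closed connected Lagrangian solution of \eqref{flow}, and let $s_j\to\infty$. We recall some consequences of Huisken's monotonicity formula and Brakke's compactness theorem \cite{huisken, ilmanen}. Along a subsequence, $M_{s_j+s}$ converges as a measure to an integral varifold which does not depend on $s$. This varifold is stationary for $\V$ and has Lagrangian tangent planes. We call it a {\em limit} of the flow. The sets $M_{s_j+s}$ converge to its support locally in Hausdorff distance, uniformly for bounded $s$.

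If the support is compact and nonempty, then connectedness makes the Hausdorff convergence global. If the support is a closed embedded $n$-dimensional submanifold $\Sigma$, then $\Sigma$ is a connected Lagrangian with $H_f=0$, and by the constancy theorem the limit is $m\Sigma$ for a positive integer $m$.

The next lemma is the argument of Simon \cite{simon} and Schulze \cite{schulze}.

\begin{lemm}\label{stable}
Let $h>0$, and suppose that $M_{s_j+s}$ converges to $\Sigma$ for $0\leq s\leq h$, both in Hausdorff distance and as a measure with multiplicity one. Then $M_s$ converges smoothly to $\Sigma$ as $s\to\infty$. If $\kappa>0$, then $\alpha$ is exact.
\end{lemm}

\begin{proof}
By the local regularity theorem \cite{white}, $M_{s_j+h/2}$ is a normal graph over $\Sigma$ which tends to zero in every $C^k$ norm. Hence $e(s)=\V(M_s)-\V(\Sigma)$ decreases to zero. Since $g$ and $f$ are real analytic, the \L ojasiewicz--Simon inequality \cite[Theorem 3]{simon} gives $\sigma>0$ and $\nu\in(0,1/2)$ such that $e^{1-\nu}\leq C\|H_f\|_{L^2}$ whenever $M_s$ is the graph of a section $u$ with $\|u\|_{C^3}\leq\sigma$.

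Start at time $s_j+h/2$. As long as this bound on $u$ holds, we have $\|\partial_su\|_{L^2}\leq-C\,\partial_se^{\nu}$, and Schauder estimates bound all higher derivatives of $u$. So $\|u\|_{L^2}=o(1)$ as $j\to\infty$, and by interpolation $\|u\|_{C^k}=o(1)$ for every $k$. Therefore the bound never fails, and $M_s\to\Sigma$ smoothly. In particular $[\alpha_s]\to0$, and the last claim follows from \eqref{alpha}.
\end{proof}

Lemmas \ref{evol}, \ref{degree} and \ref{stable} involve only a neighborhood of $\Sigma$. They apply to an immersed $\Sigma$ after we pull back $g$, $J$ and $f$ to a thin disc bundle over it and lift $M_s$.

\section{Statement of results}\label{statement}

Let $(L_t)_{0\leq t<T}$ be a mean curvature flow of closed connected Lagrangians in $\C^n$, and let $x_0\in\C^n$. The {\em rescaled flow}
$$M_s=\frac{L_t-x_0}{\sqrt{2(T-t)}},\qquad s=-\frac12\log(2(T-t)),$$
solves \eqref{flow} in setting (II). Its limits are the {\em tangent flows} at $(x_0,T)$. If $M_s$ converges smoothly, then the tangent flow is unique and the singularity is of Type I. In Theorems A and C, submanifolds are smooth, nonempty and of dimension $n$.

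\begin{thma}
Suppose that $L_t$ is embedded for $t$ close to $T$, and that some tangent flow at $(x_0,T)$ is supported on a closed embedded submanifold $\Sigma$. If $L_0$ is monotone, or if $b_1(L_0)\leq1$, then the tangent flow has multiplicity one and $M_s$ converges smoothly to $\Sigma$.

Conversely, if the multiplicity is one, then $L_0$ is monotone with constant $2T$.
\end{thma}

There are two obstacles to deducing this from Theorem \ref{AK}. First, a Lagrangian close to $\Sigma$ need not be exact in $T^*\Sigma$, since it may contain very long loops. Second, a projection of degree one may still have many sheets whose orientations cancel. We remove both by showing that the primitive $\beta$ of $\eta$ is almost constant at every time. Informally, sheets with opposite orientations have different angles, and so the values of $\beta$ on them would drift apart.

For oriented surfaces, compactness of the support is enough.

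\begin{thmb}
Suppose that $n=2$, that $L_t$ is oriented and is embedded for $t$ close to $T$, and that some tangent flow at $(x_0,T)$ has compact nonempty support. Then $M_s$ converges smoothly to an immersed self-shrinking torus, the tangent flow has multiplicity one almost everywhere, and $L_0$ is monotone.
\end{thmb}

Theorem A has the following counterpart at infinite time.

\begin{thmc}
Let $(M_s)_{s\geq0}$ be a mean curvature flow of closed connected Lagrangians in a compact K\"ahler--Einstein manifold, embedded for all large $s$. Assume that $\alpha$ is exact on $M_0$ and, if $\kappa=0$, that $b_1(M_0)=0$. If some limit of the flow is supported on a closed embedded submanifold $\Sigma$, then $M_s$ converges smoothly to $\Sigma$ with multiplicity one.
\end{thmc}

For stationary Lagrangians we need neither a cohomological hypothesis nor a volume bound.

\begin{thmd}
In setting {\rm(I)} with $\kappa\neq0$, or in setting {\rm(II)}, let $\Sigma$ be a closed connected embedded Lagrangian with $H_f=0$. For every $k$ and every $\varepsilon>0$ there is $\delta>0$ with the following property. Every nonempty closed embedded Lagrangian with $H_f=0$ which lies in the $\delta$-neighborhood of $\Sigma$ is the graph of a normal section over $\Sigma$ with $C^k$ norm less than $\varepsilon$.
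\end{thmd}

\section{Proof of Theorem A}\label{A}

Keep $\Sigma$ and $U$ as in Section \ref{prelim}. We consider a sequence $(M^j_s)_{0\leq s\leq3}$ of closed connected immersed Lagrangian solutions of \eqref{flow} in $U$ such that
\begin{equation}\label{hyp}
\V(M^j_0)\leq V_0,\qquad \V(M^j_0)-\V(M^j_3)\to0,\qquad \delta_j:=\sup_{s}\sup_{M^j_s}r\to0.
\end{equation}
Constants do not depend on $j$. Integrating \eqref{dist} and the identity $\partial_sd\mu=-|H_f|^2d\mu$, we find
\begin{equation}\label{small}
\int_0^3\int_{M^j_s}\left(\tau^2+|H_f|^2\right)d\mu\,ds\to0.
\end{equation}
By \eqref{tilt}, the same holds for $E^2$.

\begin{prop}\label{osc}
Fix $b>0$. Let $\sigma_j\in[1,3]$ be times at which all periods of $\eta$ on $M^j_{\sigma_j}$ lie in $b\Z$. Then $M^j_{\sigma_j}$ is exact for large $j$, and the oscillation of $\beta$ on $M^j_{\sigma_j}$ tends to zero.
\end{prop}

\begin{proof}
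Take $w=\beta+a\gamma$ as in Lemma \ref{evol}, with $a(\sigma_j)=0$. Its periods lie in $b\Z$ at time $\sigma_j$, and hence at all times. We regard $w$ as a map to $\R/b\Z$. Since $|\alpha|=|H_f|$,
\begin{equation}\label{grad}
|\nabla w|\leq C\delta_j+C|\sigma_j-s|\,|H_f|.
\end{equation}

Embed a neighborhood of $\overline U$ isometrically in a Euclidean space. There the velocity of the flow is $H_f=\vec H+\Xi$, where $\vec H$ is the Euclidean mean curvature and $\Xi$ is a normal field with $|\Xi|\leq C$. For $y\in U$ and $s<\sigma_j$ set
$$\Phi=\frac{e^{-|x-y|^2/4(\sigma_j-s)}}{(4\pi(\sigma_j-s))^{n/2}},\qquad Z=\vec H+\frac{(x-y)^{\bot}}{2(\sigma_j-s)}+\frac{\Xi}{2}.$$
For a smooth function $\phi$, Huisken's formula \cite{huisken} takes the form
\begin{equation}\label{huisken}
\frac{d}{ds}\int_{M^j_s}\phi\,\Phi\dH=\int_{M^j_s}\left((\partial_s-\Delta)\phi-|Z|^2\phi+\tfrac14|\Xi|^2\phi\right)\Phi\dH.
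\end{equation}
Because $\sigma_j\geq1$, we have $\Phi\leq1$ at $s=0$. Taking $\phi=1$ therefore gives
\begin{equation}\label{entropy}
\sup_{s<\sigma_j}\int_{M^j_s}\Phi\dH+\int_0^{\sigma_j}\int_{M^j_s}|Z|^2\Phi\dH ds\leq C.
\end{equation}

Let $Q=|\nabla w|^2+|(\partial_s-\Delta)w|$. We claim that
\begin{equation}\label{error}
e_j:=\sup_{y\in U}\int_0^{\sigma_j}\int_{M^j_s}Q\,\Phi\dH ds\to0.
\end{equation}
By \eqref{heat}, $Q\leq|\nabla w|^2+C|\nabla w|+|E|$. Fix $h\in(0,1)$. On $[0,\sigma_j-h]$ we have $\Phi\leq h^{-n/2}$, so the contribution of this interval tends to zero by \eqref{small} and \eqref{grad}. For the remaining interval, recall that $U$ is bounded. The definition of $Z$ then gives $(\sigma_j-s)|H_f|\leq(\sigma_j-s)|Z|+C$, and so
$$Q\leq C+Ch^2|Z|^2\qquad\mbox{for }\sigma_j-h\leq s<\sigma_j.$$
By \eqref{entropy}, this interval contributes at most $Ch$. As $h$ is arbitrary, \eqref{error} follows.

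Now fix a small $\varepsilon>0$ and a smooth function $\chi:\R/b\Z\to[0,1]$, supported in $(-\varepsilon,\varepsilon)$, with $\chi(0)=1$. Let $\ell$ be a value taken by $w$ at time $\sigma_j$, and let $y$ be the position of a point where it is taken. The function $\phi=\chi(w-\ell)$ satisfies
$$|(\partial_s-\Delta)\phi|\leq C_\varepsilon Q\qquad\mbox{and}\qquad\liminf_{s\uparrow\sigma_j}\int_{M^j_s}\phi\,\Phi\dH\geq1.$$
Integrating \eqref{huisken}, we obtain
$$1\leq C\int_{M^j_0}\phi\,d\mu+C_\varepsilon e_j,$$
where $C$ does not depend on $\varepsilon$. Thus there is $c>0$, independent of $\varepsilon$, such that for all large $j$ and all such values $\ell$
$$\mu\left(\{q\in M^j_0:\ \mathrm{dist}(w(q),\ell)<\varepsilon\}\right)\geq c.$$

Values at distance at least $2\varepsilon$ from each other give disjoint sets. Hence the image of $w$ at time $\sigma_j$ contains at most $V_0/c$ points with mutual distances at least $2\varepsilon$. The image is connected, so its length is at most $2\varepsilon(V_0/c+1)$. For small $\varepsilon$ it is a proper arc of $\R/b\Z$. Since $w=\beta$ at time $\sigma_j$, the function $\beta$ is single-valued at that time, with oscillation at most $C\varepsilon$.
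\end{proof}

Next we use this estimate at two different times to rule out cancellation.

\begin{prop}\label{volume}
Assume in addition that every $M^j_s$ is embedded, that $\alpha$ is exact on it, and that the periods of $\eta$ on it lie in a fixed group $b\Z$. Then
$$\limsup_{j\to\infty}\V(M^j_0)\leq\V(\Sigma).$$
\end{prop}

\begin{proof}
Let $w=\beta+a\gamma$, where
$$a(s)=\int_1^se^{-\kappa(s-u)}du.$$
Apply Proposition \ref{osc} with $\sigma_j=1$. For large $j$ the function $w$ is single-valued, and so are $\gamma$ and $\beta$. After subtracting a constant from $\beta$, we have $\sup_{M^j_1}|w|\to0$. By \eqref{heat},
$$\frac{d}{ds}\int_{M^j_s}w^2d\mu\leq\int_{M^j_s}\left(w^2+E^2\right)d\mu.$$
Hence $\|w\|_{L^2(M^j_s)}\to0$ uniformly for $1\leq s\leq3$.

By \eqref{small} there are times $\sigma_j\in[2,3]$ such that $N_j=M^j_{\sigma_j}$ satisfies $\int_{N_j}\tau^2d\mu\to0$. By Proposition \ref{osc}, the oscillation of $\beta$ on $N_j$ tends to zero. Since $a(\sigma_j)$ is bounded away from zero, $\gamma=(w-\beta)/a$ is within $o(1)$ of a constant in $L^2(N_j)$.

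According to \eqref{key}, the angle of $N_j$ has a real-valued lift $\theta$ which differs from $\gamma+\kappa\beta$ by a constant. So $\|\theta-c_j\|_{L^2(N_j)}\to0$ for some constants $c_j$, and
\begin{align*}
\left|\int_{N_j}\cos\theta\,d\mu\right|&=|\cos c_j|\,\V(N_j)+o(1)\\
&=\int_{N_j}|\cos\theta|\,d\mu+o(1)=\V(N_j)+o(1).
\end{align*}
In the last step we used $1-|\cos\theta|\leq\sin^2\theta$ and \eqref{tilt}. Lemma \ref{degree} now gives $\V(N_j)\leq\V(\Sigma)+o(1)$, and the result follows from \eqref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $s_j\to\infty$ be a sequence along which the rescaled flow converges to $m\Sigma$. For large $j$, the flows $M^j_s=M_{s_j+s}$, $0\leq s\leq 3$, lie in $U$ and satisfy \eqref{hyp}.

We first show that $\alpha$ is exact. If $L_0$ is monotone with constant $c$, then on $(L_0-x_0)/\sqrt{2T}$ we have
$$[\alpha]=\left(1-\frac{c}{2T}\right)[\omega(\cdot,H)],$$
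so the periods of $\alpha$ form a discrete group. This is also true if $b_1(L_0)\leq1$. By \eqref{alpha}, the group of periods of $\alpha$ on $M_s$ is $e^{2s}b_0\Z$ for some $b_0\geq0$.

Suppose that $b_0>0$. For large $j$ there are two distinct times $s$ in $[s_j+1,s_j+3]$ with $e^{2s}b_0\in\pi\Z$. By \eqref{key}, the periods of $\eta$ at these times lie in $\frac{\pi}{2}\Z$. By Proposition \ref{osc} they vanish, and so $[\alpha]=[d\theta]$ at both times. But $[d\theta]$ is constant on the interval, whereas $[\alpha]$ is nonzero and grows exponentially. This contradiction shows that $b_0=0$.

It follows from \eqref{key} that the periods of $\eta$ on every $M^j_s$ lie in $\frac{\pi}{2}\Z$. Proposition \ref{volume} gives $m\V(\Sigma)\leq\V(\Sigma)$. Therefore $m=1$, and Lemma \ref{stable} gives smooth convergence.

Conversely, if $m=1$, then $\alpha$ is exact by Lemma \ref{stable}. At $t=0$ this says that $[\lambda]=2T[\omega(\cdot,H)]$ on $L_0$.
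\end{proof}

\section{Proof of Theorem B}\label{B}

A closed oriented surface embedded in $\C^2$ has normal Euler number zero. If it is Lagrangian, its tangent and normal bundles are isomorphic. Hence $L_t$ is a torus.

Let $s_j$ be a sequence which produces the given tangent flow. After changing each $s_j$ by at most one, we may assume that the surfaces $M_{s_j}$ lie in a fixed ball, that their areas are bounded above and away from zero, and that
\begin{equation}\label{ps}
\int_{M_{s_j}}|\alpha|^2\,d\mathcal H^2\to0.
\end{equation}
Parametrize $M_{s_j}$ by an orientation preserving conformal map
$$F_j:\C/(\Z+\zeta_j\Z)\to\C^2,\qquad |\mathrm{Re}\,\zeta_j|\leq\tfrac12,\quad\mathrm{Im}\,\zeta_j>0,\quad|\zeta_j|\geq1.$$

\begin{prop}\label{tori}
Along a subsequence, $\zeta_j$ converges and $F_j$ converges in $W^{1,3}$ to a smooth self-shrinking Lagrangian immersion $G$ of a torus.
\end{prop}

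\begin{proof}
In this proof $\theta$ is the angle with respect to $dz_1\wedge dz_2$, the domain has the coordinate $z=u+iv$, and all norms refer to its flat metric. Note that \eqref{ps} is conformally invariant.

Let $K(z_1,z_2)=(-\bar z_2,\bar z_1)$. This map is antilinear, $K^2=-1$, and $\det(Y,KY)=|Y|^2$. For $F=F_j$, the vectors $F_u$ and $F_v$ have the same length and are Hermitian orthogonal. Thus
\begin{equation}\label{system}
F_v=e^{i\theta}KF_u,\qquad d\theta=F^*\lambda+\alpha.
\end{equation}
In particular, $\|dF\|_{L^2}$ and $\|d\theta\|_{L^2}$ are bounded.

\smallskip
{\em Step 1: discs of small area.} On a disc set $\psi=e^{-i\theta/2}F_u$, so that $F_v=e^{i\theta/2}K\psi$. The identity $F_{uv}=F_{vu}$ becomes
\begin{equation}\label{dirac}
\psi_v-K\psi_u=\tfrac i2\left(\theta_uK\psi-\theta_v\psi\right).
\end{equation}
The left side is a Cauchy--Riemann operator with constant coefficients. Let $\chi$ be a cutoff function on the unit disc. The Calder\'on--Zygmund inequality gives
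$$\|\chi\psi\|_{W^{1,4/3}}\leq C\|d\theta\|_{L^2}\|\chi\psi\|_{L^4}+C_\chi\|\psi\|_{L^2}.$$
Moreover $W^{1,4/3}\subset L^4$, and $\|d\theta\|_{L^2}\leq C\|\psi\|_{L^2}+o(1)$. So there is $\varepsilon_0>0$ such that, if the image of the disc has area $\|\psi\|^2_{L^2}\leq\varepsilon_0$, then $\psi$ is bounded in $W^{1,4/3}_{loc}$.

In that case, along a subsequence, $\psi$ converges in $L^3_{loc}$ and $e^{i\theta/2}$ converges almost everywhere. Hence $F_j$ converges in $W^{1,3}_{loc}$ and $d\theta$ converges in $L^2_{loc}$. The limit $G$ solves \eqref{system} and \eqref{dirac} with $\alpha=0$. For the limit, $\psi$ and $d\theta$ lie in $L^4_{loc}$, so $G$ is smooth by elliptic bootstrapping.

Where $dG\neq0$, the map $G$ is a Lagrangian self-shrinker. The intrinsic Laplacian of $\theta$ is then $\langle Jx,H\rangle$, which is the derivative of $\theta$ in the direction $x^{\top}$. In conformally invariant form,
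\begin{equation}\label{harmonic}
\mathrm{div}\bigl(e^{-|G|^2/2}\nabla\theta\bigr)=0.
\end{equation}
This holds trivially in the interior of $\{dG=0\}$, and so it holds everywhere by continuity. Note also that if $\theta$ is constant, then $G$ is harmonic by \eqref{system}.

\smallskip
{\em Step 2: limits defined on $\C/\Z$ or on $\C$ are constant.} By conformal invariance it suffices to treat $\C/\Z$. The limit $G$ is bounded and $d\theta\in L^2$. The integrals
$$\int_0^1\theta_u\,du\qquad\mbox{and}\qquad\int_0^1e^{-|G|^2/2}\theta_v\,du$$
are independent of $v$ and square integrable in $v$, so both vanish. Thus $\theta$ is real-valued. Multiply \eqref{harmonic} by $\theta$ and integrate over $\{|v|<R\}$. As the second integral above vanishes, we may subtract from $\theta$ its mean on each boundary circle. By the Poincar\'e inequality,
$$\int_{\{|v|<R\}}|\nabla\theta|^2\leq C\int_{\{|v|=R\}}|\nabla\theta|^2.$$
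The right side tends to zero along some sequence $R\to\infty$. So $\theta$ is constant, and the bounded harmonic map $G$ is constant.

\smallskip
{\em Step 3: area does not concentrate.} Let $\varrho_j$ be the largest radius, not exceeding $1/4$, such that the image of every disc of that radius has area at most $\varepsilon_0$. Suppose that $\varrho_j\to0$ along a subsequence. Rescale to unit size a disc of radius $\varrho_j$ whose image has area exactly $\varepsilon_0$. By Step 1 we obtain a nonconstant limit on $\C$, which contradicts Step 2. Hence $\varrho_j$ is bounded away from zero.

\smallskip
{\em Step 4: the conformal structure does not degenerate.} Suppose that $\mathrm{Im}\,\zeta_j\to\infty$. By the previous steps, every sequence of translates of $F_j$ has a subsequence which converges locally uniformly to a constant on $\C/\Z$. Thus $\sup|F_j-\bar F_j|\to0$, where $\bar F_j(v)$ is the mean of $F_j$ in the variable $u$. Since $|\Delta F|=|d\theta||F_u|$,
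\begin{align*}
\mathcal H^2(M_{s_j})=\int|F_u|^2&\leq\int|\nabla(F-\bar F)|^2=-\int\langle F-\bar F,\Delta F\rangle\\
&\leq\sup|F-\bar F|\,\|d\theta\|_{L^2}\|F_u\|_{L^2}\to0.
\end{align*}
This contradicts the lower bound on the area. So, along a subsequence, $\zeta_j$ converges. After we identify the tori linearly, $F_j$ converges in $W^{1,3}$ to a nonconstant map $G$.

\smallskip
{\em Step 5: the limit is an immersion.} As $G$ is not constant, the complex-valued function $\theta_z$ does not vanish identically. By \eqref{harmonic}, $|\partial_{\bar z}\theta_z|\leq C|\theta_z|$. By Carleman's similarity principle, the zeros of $\theta_z$ are isolated and have positive index. The indices of a function on a closed surface add up to zero, so $\theta_z$ has no zeros. Since $d\theta=G^*\lambda$, the weakly conformal map $G$ has $dG\neq0$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem B]
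Let $S$ be the domain of $G$. Let $N$ be a thin disc bundle in its normal bundle, equipped with the structures pulled back from $\C^2$. Since $F_j\to G$ uniformly, $F_j$ lifts to $N$. The lifts converge in $W^{1,3}$ to the zero section, and hence also as measures, with multiplicity one.

By \eqref{dist} and the maximum principle, the lifted flow satisfies $r\leq o(1)+C(s-s_j)$. So it stays in $N$ on an interval $[s_j,s_j+h]$, with $h>0$ fixed. The integral of $|H_f|^2$ over this interval tends to zero. Therefore the lifted flows converge to the static zero section with multiplicity one, and by the monotonicity formula also in Hausdorff distance. Lemma \ref{stable} shows that $M_s$ converges smoothly to $G$, up to reparametrization, and that $\alpha$ is exact. In particular, $L_0$ is monotone.

It remains to prove that $G$ is injective outside a null set. Small discs in $S$ are mapped to real analytic surfaces. Call two points of $S$ equivalent if they have the same image and the corresponding germs of surfaces coincide. By analyticity this relation is closed in $S\times S$, and it is locally the graph of a diffeomorphism. Hence the quotient $S'$ is a closed surface, $S\to S'$ is a finite covering, and $G$ descends to a self-shrinking immersion of $S'$. Two analytic surfaces that meet in a set of positive area share a germ. So the immersion of $S'$ is injective outside a null set.

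Let $U\subset T^*S'$ be a Weinstein neighborhood for this immersion. For large $s$, the surface $M_s$ lifts to a Lagrangian in $U$ which is $C^1$-close to the covering $S\to S'$. The lift is embedded because $M_s$ is. Its angle, in the sense of \eqref{key}, is close to zero, so $d\theta$ is exact. As $\alpha$ is exact, so is $\eta$. By Theorem \ref{AK} the covering $S\to S'$ is a homotopy equivalence, and therefore it has one sheet.
\end{proof}

\section{Proof of Theorems C and D}\label{CD}

\begin{proof}[Proof of Theorem C]
Suppose that $M_{s_j}$ converges to $m\Sigma$. For large $j$, the flows $M_{s_j+s}$, $0\leq s\leq3$, lie in $U$ and satisfy \eqref{hyp}. By \eqref{alpha}, $\alpha$ is exact at all times. If $\kappa\neq0$, then the periods of $\eta$ lie in $(\pi/|\kappa|)\Z$ by \eqref{key}. If $\kappa=0$, they vanish because $b_1=0$. Proposition \ref{volume} gives $m=1$, and Lemma \ref{stable} gives smooth convergence.
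\end{proof}

In the static case the maximum principle takes the place of Proposition \ref{osc}. This is why no volume bound is needed.

\begin{proof}[Proof of Theorem D]
Let $M$ be a closed connected embedded Lagrangian with $H_f=0$ on which $r\leq\delta$. By \eqref{key} and \eqref{lap},
$$d\theta=\kappa\eta\qquad\mbox{and}\qquad\Delta_f\theta=-\kappa E.$$
So $|\Delta_f\sin^2\theta|\leq C$, with $C$ independent of $M$. By \eqref{dist}, the function $u=r^2/2+\delta\sin^2\theta$ satisfies
$$\Delta_fu\geq\tau^2-C\delta.$$
At a maximum point of $u$ we have $\tau^2\leq C\delta$, and hence $\sin^2\theta\leq C\delta$ by \eqref{tilt}. Thus $u\leq C\delta^2$ on $M$, and so $\sin^2\theta\leq C\delta$ everywhere.

For small $\delta$, the angle therefore has a real-valued lift with $|\theta|\leq C\sqrt\delta$. Since $\kappa\neq0$, it follows that $M$ is exact. Integrating \eqref{dist} gives $\int_M\tau^2d\mu\leq C\delta\,\V(M)$. By Lemma \ref{degree},
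$$(1-C\sqrt\delta)\,\V(M)\leq\V(\Sigma).$$

Now take a sequence of such Lagrangians with $\delta\to0$. They are minimal for the metric $e^{-2f/n}g$. Any varifold limit is stationary, integral and supported in $\Sigma$, and it is nonzero by the monotonicity formula. By the constancy theorem and the last inequality, it is $\Sigma$ with multiplicity one. Allard's theorem \cite{allard} makes the convergence smooth. This proves the theorem for connected $M$.

In general, each component of $M$ is the graph in $T^*\Sigma$ of the differential of a function on $\Sigma$. Two components would meet above a maximum point of the difference of their functions. Hence $M$ is connected.
\end{proof}

\section{Examples}\label{examples}

The following known examples show the role of the hypotheses.

\subsection*{The Lagrangian condition}
Let $m\geq2$. As in \cite{AAAW}, consider the curves
$$\Gamma_t(u)=\bigl(p(t)e^{imu},\,q(t)e^{i(m+1)u}\bigr)\subset\C^2,\qquad p,q>0.$$
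They are embedded and isotropic. They move by mean curvature when
$$p'=-\frac{m^2p}{m^2p^2+(m+1)^2q^2},\qquad q'=-\frac{(m+1)^2q}{m^2p^2+(m+1)^2q^2}.$$
Then $(p^2+q^2)'=-2$, and $q$ is a constant multiple of $p^{(m+1)^2/m^2}$. So the curves shrink to the origin with $q/p\to0$, and the tangent flow is a round circle of multiplicity $m$.

\subsection*{Embeddedness}
A finite cover of a shrinking Clifford torus shows that Theorems A and B fail for immersed flows. For Theorem D there are examples that are not covers of $\Sigma$. The self-shrinking curves of Abresch and Langer \cite{AL} include arbitrarily long ones in every neighborhood of the unit circle. Their products with the unit circle are immersed Lagrangian self-shrinkers which converge to the Clifford torus in Hausdorff distance, while their areas tend to infinity.

\subsection*{The Einstein constant}
Let $\Sigma$ be a smooth complex curve of genus at least two in a K3 surface with a Ricci-flat K\"ahler metric. The general member of the linear system $|2\Sigma|$ is smooth and connected, and there are such members converging to $2\Sigma$. After a hyperk\"ahler rotation, all of these surfaces are embedded special Lagrangians. Hence Theorem D is false when $\kappa=0$.

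\end{document}
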